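\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prob}[theorem]{Problem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HF}{\widehat{\mathit{HF}}}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title[Diffeomorphic 4-manifolds, volume and Floer homology]{Diffeomorphic 4-manifolds, hyperbolic volume and Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K10, 57K18, 57K32, 57R65}
\keywords{Dehn surgery; 2-handle addition; hyperbolic volume; Floer homology}

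\begin{document}

\begin{abstract}
We show that the rank of Floer homology gives no upper bound on hyperbolic volume. There are hyperbolic knots of arbitrarily large volume whose knot Floer homologies have the same rank. There are also hyperbolic homology spheres of arbitrarily large volume whose Heegaard Floer homologies, and whose framed instanton homologies, have the same rank. The examples come from a geometric strengthening of the solution of Kirby's Problem 3.6 (D): for every $n\neq 0$, a single $4$-manifold is the $n$-trace of hyperbolic knots of unbounded volume.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $K$ be a knot in $S^3$. We write $M_K(r)$ for the result of $r$-surgery on $K$. For an integer $n$, we write $X_K(n)$ for the \emph{$n$-trace} of $K$, the union of $B^4$ and an $n$-framed $2$-handle along $K$. Orientation preserving diffeomorphism is denoted by $\approx$. If $K$ is hyperbolic, $\vol(K)$ is the volume of its complement. Heegaard Floer groups have coefficients in $\F=\Z/2$, and framed instanton homology $I^\#$ has coefficients in $\C$.

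Abe and Jong \cite{AJ} proved that, for each $n$, some $4$-manifold is the $n$-trace of infinitely many knots. This settled a strong form of Problem 3.6 (D) of \cite{Kirby}; see also \cite{AJLO}. One would like to know how much of the geometry of a knot survives in its trace. We study this together with a question that turns out to be closely related.

\begin{prob}\label{prob:volume}
Is the volume of a hyperbolic knot $K$ bounded above
\begin{enumerate}
\item in terms of the $4$-manifold $X_K(n)$, or
\item in terms of the rank of the knot Floer homology $\HFK(K)$?
\end{enumerate}
\end{prob}

There is evidence for a positive answer to both parts. The families with a common surgery in \cite{Osoinach, Teragaito, AJOT, LO} are obtained by Dehn filling a fixed link exterior, so they have bounded volume. Futer, Kalfagianni and Purcell \cite{FKP} bound $\vol(K)$ in terms of any surgery whose slope has length at least a fixed number greater than $2\pi$. Baker \cite{Baker} found knots of large volume with lens space surgeries, but the lens space varies with the knot.

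As for (2), the rank of $\HFK(K)$ of an alternating knot is its determinant \cite{OSalt}, and Stoimenow \cite{Stoimenow} bounded the volume of such a knot by a multiple of the logarithm of the determinant. Champanerkar, Kofman and Purcell \cite{CKP} conjectured a logarithmic bound for all hyperbolic knots in terms of the rank of reduced Khovanov homology. Over $\mathbb Q$ that rank is at least the rank of knot Floer homology \cite{Dowlin}. Baldwin and Sivek \cite{BSfibered} obtained volume bounds for fibered knots from the knot Floer homology of cyclic branched covers. The infinite families with equal knot Floer homology in \cite{HW, Wang} come from twisting a band, so they too have bounded volume.

We answer both parts of Problem~\ref{prob:volume} in the negative.

\begin{theorem}\label{thm:main}
For every integer $n\neq 0$, there are hyperbolic knots $J_1,J_2,\dots$ such that
\[ X_{J_1}(n)\approx X_{J_2}(n)\approx\cdots \qquad\text{and}\qquad \vol(J_i)\to\infty . \]
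\end{theorem}

\begin{theorem}\label{thm:floer}
There are hyperbolic knots $J_1,J_2,\dots$ with $\vol(J_i)\to\infty$ that have the following properties.
\begin{enumerate}
\item $\dim\HFK(J_i)$ does not depend on $i$.
\item For every rational number $r\neq0$, neither $\dim\HF(M_{J_i}(r))$ nor $\dim I^\#(M_{J_i}(r))$ depends on $i$.
\item If the denominator of $r$ is at least $12$, then the manifolds $M_{J_i}(r)$ are hyperbolic and their volumes tend to infinity.
\end{enumerate}
\end{theorem}

Taking $r=1/12$ gives hyperbolic integral homology spheres with constant Floer ranks and unbounded volume. Thus no function of these ranks, however fast it grows, bounds the volume of a knot or of a closed manifold.

Theorem~\ref{thm:floer} is about ranks. We do not know whether the bigraded groups $\HFK(J_i)$ can be made isomorphic, and the conjecture of \cite{CKP} on Khovanov homology is not decided here. Our method also does not cover $n=0$ in Theorem~\ref{thm:main}.

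The construction was suggested by the operation $(*n)$ of \cite{AJ}. Abe and Jong control its effect on the Alexander polynomial by a matrix in $SL_2(\Z)$ of trace $n+2$. We realize such a matrix by a diffeomorphism of a once-punctured torus in the surgered manifold. The orbit of one curve under this diffeomorphism consists of knots with $S^3$ surgeries.

The plan is as follows. Section~\ref{sec:construction} constructs the knots, and Section~\ref{sec:extension} identifies their traces. In Section~\ref{sec:proof} we show that their volumes grow at least linearly, which proves Theorem~\ref{thm:main}. Section~\ref{sec:floer} deduces Theorem~\ref{thm:floer}. In Appendix~\ref{sec:triangle} we extend the conclusion for closed manifolds to all invariants satisfying a surgery triangle inequality.

\section{Construction of knots}\label{sec:construction}

Throughout Sections~\ref{sec:construction}--\ref{sec:proof}, $n$ is a fixed positive integer.

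\subsection{An arc in a thickened torus}

Let $T$ be an oriented torus, $D\subset T$ a disk, and $W=T\setminus\operatorname{int}D$. Put $I=[0,1]$ and $N=T\times I$. Let $b\subset N$ be a properly embedded arc joining the centers of $D\times\{0\}$ and $D\times\{1\}$. Parametrize a tubular neighborhood of $b$ by $D\times I$, using the identity at both ends. Let $O$ be the closure of the complement of this neighborhood. Then
\[ \partial O=W_0\cup A\cup W_1 \]
is a surface of genus two, where $W_j=W\times\{j\}$ and $A\cong\partial D\times I$ is the boundary of the tube.

\begin{definition}
The arc $b$ is \emph{excellent} if $O$ is irreducible, $\partial O$ is incompressible, $O$ contains no incompressible torus, and every incompressible properly embedded annulus in $O$ is boundary parallel.
\end{definition}

By a theorem of Myers \cite[Theorem 1.1]{Myers}, every such arc is homotopic, relative to its endpoints, to an excellent one. We fix an excellent arc $b$. Excellence is used only in Section~\ref{sec:proof}.

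By a \emph{curve} on $W$ we mean an isotopy class of non-separating simple closed curves. Curves correspond to primitive vectors in $H_1(W)=\Z^2$ up to sign. We denote their geometric intersection number by $\Delta$. Choose a diffeomorphism $\varphi$ of $W$ which is the identity on $\partial W$ and acts on $H_1(W)$ by
\[ \begin{pmatrix} n+2&-1\\ 1&0\end{pmatrix}. \]

\begin{definition}
Let $Y$ be the closed manifold obtained by gluing a copy of $W\times I$ to $O$ along their boundaries, as follows. We identify $(x,0)$ with $(x,0)\in W_0$, and $(x,1)$ with $(\varphi(x),1)\in W_1$. We identify $\partial W\times I$ with $A$ by the parametrization.
\end{definition}

The manifold $Y$ is orientable, and we fix an orientation. The meridian of $b$ bounds $W_0$, so $H_1(O)\cong H_1(T)$. The Mayer--Vietoris sequence identifies $H_1(Y)$ with the cokernel of $1-\varphi_*$. Hence
\begin{equation}\label{eq:homology}
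|H_1(Y)|=|2-\tr\varphi_*|=n .
\end{equation}

\subsection{Surgery on level curves}

For a curve $\alpha$ on $W$ and $0<s<1$, we regard $\alpha\times\{s\}\subset W\times I$ as a knot in $Y$. We always frame it by the level surface $W\times\{s\}$. Let $L(\alpha,\beta)$ be the manifold obtained from $N$ by attaching a solid torus with meridian $\alpha$ to $T\times\{0\}$ and a solid torus with meridian $\beta$ to $T\times\{1\}$. It is $S^3$ if $\Delta(\alpha,\beta)=1$, and it is $S^1\times S^2$ if $\alpha=\beta$.

\begin{lem}\label{lem:level}
Let $\alpha$ and $\beta$ be curves on $W$.
\begin{enumerate}
\item Surgery on $\alpha\times\{1/2\}\subset Y$ gives $L(\alpha,\varphi(\alpha))$.
\item If $\Delta(\alpha,\beta)=1$, then surgery on the link $\alpha\times\{1/3\}\cup\beta\times\{2/3\}$ gives $L(\alpha,\varphi(\beta))$.
\end{enumerate}
\end{lem}

\begin{proof}
Surgery on a level curve with the surface framing can be performed in three steps. Cut along the level surface, attach a $2$-handle along the curve to each of its two copies, and glue the two compressed copies together. Compressing $W$ along a curve gives a disk.

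In (1), the surgered copy of $W\times I$ is therefore divided into two pieces by a disk with boundary $\partial W\times\{1/2\}$. Each piece is a product $W\times I$ with a $2$-handle attached along $\alpha$, that is, a solid torus with meridian $\alpha$. A collar of the dividing disk is a $2$-handle attached to $O$ along the core of $A$. Its union with $O$ is $N$. The two solid tori are attached to $N$ with meridians $\alpha$ and $\varphi(\alpha)$.

In (2), two disks divide the surgered product into three pieces. The outer pieces are solid tori with meridians $\alpha$ and $\beta$. The middle piece is $W\times[1/3,2/3]$ with $2$-handles attached along $\alpha$ at the bottom and $\beta$ at the top. Since $\Delta(\alpha,\beta)=1$, it is a ball. It meets $O$ in a subannulus of $A$, so it is again a $2$-handle whose union with $O$ is $N$.
\end{proof}

\subsection{Construction}

Let $\gamma_0$ be the curve $(1,0)$, and put $\gamma_k=\varphi^k(\gamma_0)$. Since $\gamma_1=(n+2,1)$, we have $\Delta(\gamma_k,\gamma_{k+1})=1$ for all $k$. By Lemma~\ref{lem:level} (1), surgery on $\gamma_k\times\{1/2\}$ gives $S^3$.

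\begin{definition}
Let $K_k\subset S^3$ be the core of the solid torus added in this surgery.
\end{definition}

Thus $Y$ is an integral surgery on each $K_k$. The exterior of $K_k$ is the exterior of $\gamma_k\times\{1/2\}$ in $Y$.

\begin{rem}
The knot $K_k$ is the union of the cocores of the two $2$-handles attached along $\gamma_k$ in the proof of Lemma~\ref{lem:level}. It is therefore a band sum of the components of a Hopf link, with a band running along $b$. The knots with annulus presentations in \cite{AJ} have the same form. We will not need a precise comparison of $K_k\mapsto K_{k+1}$ with the operation $(*n)$.
\end{rem}

\section{Diffeomorphisms between the 4-manifolds}\label{sec:extension}

Attach a $2$-handle to $Y\times I$ along the framed knot $\gamma_k\times\{1/2\}$, and cap off the resulting $S^3$ with $B^4$. Call this manifold $X_k$, and orient it so that $\partial X_k=Y$. We orient the $3$-sphere containing $K_k$ as the boundary of this copy of $B^4$. Turned upside down, $X_k$ is a trace of $K_k$.

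The next argument is a form of Akbulut's carving \cite{Akbulut}, which is also used in \cite{AJ}. See \cite{Piccirillo, Tagami} for related formulations.

\begin{theorem}\label{thm:diffeo}
There is a sign $\varepsilon=\pm1$ such that $X_{K_k}(\varepsilon n)\approx X_{K_0}(\varepsilon n)$ for all $k$.
\end{theorem}

\begin{proof}
Attach two $2$-handles to $Y\times I$, along $\gamma_{k+1}\times\{1/3\}$ and $\gamma_k\times\{2/3\}$. By Lemma~\ref{lem:level} (2), the new boundary component is
\[ L(\gamma_{k+1},\varphi(\gamma_k))=L(\gamma_{k+1},\gamma_{k+1})=S^1\times S^2 . \]
Fill it with $S^1\times B^3$, viewed as a $3$-handle and a $4$-handle, and call the result $X$.

Attach the handle along $\gamma_k$ first. The new boundary is $S^3$, and the other attaching circle becomes a framed knot in $S^3$ with surgery $S^1\times S^2$. By Gabai's theorem \cite{Gabai}, it is a $0$-framed unknot. Every diffeomorphism of $S^1\times S^2$ extends over $S^1\times B^3$ \cite{LP}, so we may assume that the $3$-handle cancels this second $2$-handle. Hence $X\approx X_k$. Attaching the two handles in the other order gives $X\approx X_{k+1}$.

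So all the $X_k$ are diffeomorphic. The framing of a trace is determined by its intersection form, and its absolute value is $n$ by \eqref{eq:homology}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $c\subset Y$ be the core of the annulus $A$, and let $M$ be the exterior of $c$. Equivalently, $M$ is obtained by gluing $W\times I$ to $O$ along $W\times\{0,1\}$ only. Its boundary is the torus $A\cup(\partial W\times I)$. On this torus, let $\lambda$ be the slope of $\partial W$ and let $\sigma$ be the meridian of $c$. The slope $\sigma$ is the union of a vertical arc of $A$ and a vertical arc of $\partial W\times I$, so it meets $\lambda$ once.

Let $M_k$ be the exterior of $\gamma_k\times\{1/2\}$ in $M$. Filling $M_k$ along $\sigma$ gives the exterior of $K_k$. The main estimate is the following.

\begin{lem}\label{lem:technical}
The interior of $M_k$ has a complete hyperbolic metric of finite volume. Moreover, there is a constant $\delta>0$ such that, for every $k\ge2$, the cusp of $c$ has an embedded horospherical neighborhood whose boundary torus has area at least $\delta(k-1)$, and on which $\lambda$ has length $1$.
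\end{lem}

We first use this lemma to prove the theorem. We need the following case of \cite[Theorem 1.1]{FKP}, combined with geometrization.

\begin{theorem}[Futer--Kalfagianni--Purcell]\label{thm:FKP}
Let $Z$ be a hyperbolic $3$-manifold of finite volume. Let $s$ be a slope of length $\ell>2\pi$ on the boundary of an embedded horospherical neighborhood of one cusp. Then the Dehn filling $Z(s)$ is hyperbolic, and
\[ \vol(Z(s))\ge\bigl(1-(2\pi/\ell)^2\bigr)^{3/2}\vol(Z). \]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The slopes $\lambda$ and $\sigma$ generate the lattice of the torus in Lemma~\ref{lem:technical}, and $\lambda$ has length $1$. Hence $\sigma$ has length at least $\delta(k-1)$. The volume of a cusp neighborhood is half the area of its boundary, so $\vol(M_k)\ge\delta(k-1)/2$. By Theorem~\ref{thm:FKP}, for all sufficiently large $k$ the knot $K_k$ is hyperbolic and
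\[ \vol(K_k)\ge \delta k/4 . \]
By Theorem~\ref{thm:diffeo}, these knots have the same $\varepsilon n$-trace. Their mirror images have the same $(-\varepsilon n)$-trace and the same volumes. Since $n$ was an arbitrary positive integer, the theorem follows.
\end{proof}

\subsection{The manifold $M_k$}

\begin{lem}\label{lem:hyperbolic}
The manifold $M_k$ is hyperbolic, and $\pi_1(O)\to\pi_1(M_k)$ is injective.
\end{lem}

\begin{proof}
The surface $P=M_k\cap(W\times\{1/2\})$ is a properly embedded pair of pants. Cutting $M_k$ along $P$ leaves $O$ with collars attached, which we identify with $O$. Its boundary is the union of two copies of $P$ and three annuli in $\partial M_k$. These annuli are $A$, a neighborhood of $\gamma_k$ in $W_0$, and a neighborhood of $\gamma_{k+1}$ in $W_1$. Their cores are essential and pairwise non-isotopic in $\partial O$. Since $O$ is irreducible and $\partial O$ is incompressible, $P$ is incompressible, $M_k$ is irreducible, and $\pi_1(O)$ injects.

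Let $S\subset M_k$ be an incompressible torus, isotoped to meet $P$ minimally. It must meet $P$, because $O$ contains no incompressible torus. So $P$ cuts $S$ into incompressible annuli in $O$, and each of them is parallel to an annulus in $\partial O$. By minimality, none of the latter annuli lies in a copy of $P$. Each therefore consists of exactly one of the three annuli above, together with two boundary collars in the copies of $P$. It follows that $S$ can be isotoped into a collar of $\partial M_k$, so it is boundary parallel.

Finally, $\pi_1(M_k)$ contains a closed surface group of genus two. The fundamental group of a Seifert manifold with non-empty boundary is virtually the product of a free group and $\Z$, so it has no such subgroup. Thus $M_k$ is not Seifert fibered, and Thurston's hyperbolization theorem applies.
\end{proof}

Choose a base point on $\partial W_0$. Let $H_0=\pi_1(W_0)$ and $H_1=\pi_1(W_1)$, regarded as subgroups of $\pi_1(O)$ by means of a vertical arc in $A$. The group $\pi_1(\partial O)=H_0*_{\langle\lambda\rangle}H_1$ injects into $\pi_1(O)$. Hence
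\begin{equation}\label{eq:intersection}
H_0\cap H_1=\langle\lambda\rangle .
\end{equation}
Let $\Lambda=\langle\lambda,\sigma\rangle$ be the peripheral subgroup of $c$.

\begin{lem}\label{lem:cosets}
Suppose that $a,a'\in H_0$ represent different curves on $W$. Then $\Lambda a\Lambda\neq\Lambda a'\Lambda$ in $\pi_1(M_k)$.
\end{lem}

\begin{proof}
It suffices to prove this in the quotient $\pi_1(M)$. With a suitable orientation of $\sigma$, this group is an HNN extension of $\pi_1(O)$ with stable letter $\sigma$ and $\sigma H_0\sigma^{-1}=H_1$.

Suppose that $a'=\sigma^iw\sigma^j$, where $w=\lambda^ua\lambda^v$. The exponent sum of the stable letter gives $j=-i$. Exchanging $a$ and $a'$ if necessary, we may assume that $i\ge0$. If $i=0$, then $a$ and $a'$ are homologous in $W$, which is a contradiction.

Let $i\ge1$, and put $w_1=\sigma w\sigma^{-1}\in H_1$. Then $w_1\in H_0$. This is immediate if $i=1$. If $i\ge2$, it follows from Britton's lemma applied to $\sigma^{i-1}w_1\sigma^{1-i}=a'$. By \eqref{eq:intersection}, $w_1$ is a power of $\lambda$. Hence so are $w$ and $a$, which is again a contradiction.
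\end{proof}

The \emph{Farey graph} has the curves on $W$ as its vertices. Two curves are adjacent if they intersect once.

\begin{lem}\label{lem:farey}
For $k\geq 2$, every path from $\gamma_0$ to $\gamma_k$ in the Farey graph has at least $(k-1)/2$ distinct vertices.
\end{lem}

\begin{proof}
Draw the graph in the hyperbolic plane as usual, so that its edges do not cross. Since $n+2\ge3$, the map $\varphi$ has two irrational fixed points on the circle at infinity. It acts as a translation on each of the two complementary arcs.

Choose an edge $e$ which separates the fixed points, and let $x$ be its endpoint in the arc containing $\gamma_0$. At least $k-1$ of the points $\varphi^j(x)$ lie strictly between $\gamma_0$ and $\gamma_k$. For each such $j$, the edge $\varphi^j(e)$ separates $\gamma_0$ from $\gamma_k$, so the path contains one of its endpoints. No vertex is periodic under $\varphi$, so a vertex belongs to at most two of the edges $\varphi^j(e)$.
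\end{proof}

\subsection{Proof of Lemma~\ref{lem:technical}}

The first assertion is part of Lemma~\ref{lem:hyperbolic}. For the second, we find many large horoballs by following a path in the Farey graph. Estimates of cusp area in terms of such paths appear in \cite{FKPfarey, FS}. We use two known results.

\begin{theorem}[Thurston {\cite[Theorem 1.2]{Thurston}}]\label{thm:compact}
For an acylindrical $3$-manifold, such as $O$, the space of conjugacy classes of discrete faithful representations of the fundamental group in $PSL_2(\C)$ is compact.
\end{theorem}

\begin{theorem}[Bowditch {\cite[Theorem 1]{Bowditch}}]\label{thm:bowditch}
Let $\rho\colon\pi_1(W)\to SL_2(\C)$ be a faithful representation with $\tr\rho(\partial W)=-2$. For every $R\ge2$, the curves $\alpha$ with $|\tr\rho(\alpha)|\le R$ span a connected subgraph of the Farey graph.
\end{theorem}

Let $\rho_k$ be the holonomy representation of $M_k$. By Lemma~\ref{lem:hyperbolic}, it restricts to a discrete faithful representation of $\pi_1(O)$. The manifold $O$ does not depend on $k$. So Theorem~\ref{thm:compact} gives a constant $R\ge2$ such that the fixed curve $\gamma_0\subset W_0$ satisfies
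\[ |\tr\rho_k(\gamma_0)|\le R\qquad\text{for all } k . \]
The curve $\gamma_k\subset W_0$ is peripheral in $M_k$, so $|\tr\rho_k(\gamma_k)|=2$.

Lift $\rho_k|_{H_0}$ to $SL_2(\C)$. The element $\lambda$ is parabolic, and it is the commutator of a basis of $H_0$. Its trace is $-2$, because trace $+2$ would make the representation reducible. By Theorem~\ref{thm:bowditch} and Lemma~\ref{lem:farey}, there are distinct curves $\alpha_1,\dots,\alpha_m$ on $W_0$ with
\[ m\ge (k-1)/2 \qquad\text{and}\qquad |\tr\rho_k(\alpha_j)|\le R . \]

From now on we identify elements of $\pi_1(M_k)$ with their holonomies. Work in the upper half-space model, normalized so that
\[ \lambda=-\begin{pmatrix}1&2\\0&1\end{pmatrix}. \]
Then $\Lambda$ is the stabilizer of $\infty$, and it acts on $\C$ as a lattice of translations. By Shimizu's lemma, every element outside $\Lambda$ has lower left entry of absolute value at least $1/2$. Hence the distinct translates of the horoball $B=\{\text{height}>2\}$ are disjoint, and $B/\Lambda$ is an embedded cusp neighborhood. On its boundary, $\lambda$ has length $1$.

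Diffeomorphisms of $W$ fixing $\partial W$ act transitively on curves. So we can represent $\alpha_j$ by an element $a_j\in H_0$ for which $\lambda=a_jb_ja_j^{-1}b_j^{-1}$ with $b_j\in H_0$. The element $a_j^{-1}\lambda$ is conjugate to $a_j^{-1}$. If $z_j$ is the lower left entry of $a_j$, this gives
\[ \tr a_j=\tr(a_j^{-1}\lambda)=-\tr a_j+2z_j . \]
Thus $z_j=\tr a_j$. The horoball $a_j(B)$ therefore has Euclidean diameter
\[ \frac{1}{2|z_j|^2}\ge\frac{1}{2R^2}. \]

By Lemma~\ref{lem:cosets}, the horoballs $ga_j(B)$, for $g\in\Lambda$ and $1\le j\le m$, are all distinct. Hence they are disjoint, and their points of tangency with $\C$ are at distance at least $1/(2R^2)$ from each other. The open disks of radius $1/(4R^2)$ about these points are disjoint. So the Euclidean area of $\C/\Lambda$ is at least $m\pi/(16R^4)$.

The torus $\partial B/\Lambda$ lies at height $2$, so its area is at least $m\pi/(64R^4)$. This proves Lemma~\ref{lem:technical}, with $\delta=\pi/(128R^4)$. \qed

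\section{Proof of Theorem~\ref{thm:floer}}\label{sec:floer}

It remains to see that a single surgery bounds all the ranks in question. For surgeries on a knot this is known.

Let $C$ be the knot Floer complex of $K$ over the ring $\F[U,V]$. It is free and finitely generated, and $U$ and $V$ have Alexander degrees $-1$ and $1$. We have $\HFK(K)=H_*(C/(U,V))$. Write
\[ \widehat A=C/UVC=\bigoplus_{s\in\Z}\widehat A_s \]
for the splitting by Alexander degree. The $\widehat A_s$ are the complexes with that name in \cite{OSrational}. Put
\[ e_s=\dim H_*(\widehat A_s)-1,\qquad S(K)=\sum_s e_s . \]
Then $e_s=e_{-s}\ge0$, and only finitely many $e_s$ are non-zero.

Setting $U=0$ and $V=1$ gives maps $v_s\colon H_*(\widehat A_s)\to\HF(S^3)=\F$, which satisfy $v_{s+1}\circ V=v_s$. The invariant $\nu(K)$ is the least $s$ for which $v_s\neq0$. We call $K$ \emph{normalized} if $\nu(K)$ is at least the value of $\nu$ on the mirror image of $K$. In that case $\nu(K)\ge0$. Every knot or its mirror image is normalized.

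\begin{prop}\label{prop:formulas}
Let $p/q\neq0$ be in lowest terms, with $q>0$.
\begin{enumerate}
\item \textup{(Ozsv\'ath--Szab\'o \cite[Section 9]{OSrational}.)} If $K$ is normalized and $\nu=\nu(K)$, then
\[ \dim\HF(M_K(p/q))=
\begin{cases}
p+2\max\{0,(2\nu-1)q-p\}+qS(K)&\text{if }\nu>0,\\
|p|+qS(K)&\text{if }\nu=0.
\end{cases} \]
\item \textup{(Baldwin--Sivek \cite[Theorem 1.1]{BSconcordance}.)} There are integers $r_0(K)\ge0$ and $\nu^\#(K)$, independent of $p/q$, such that
\[ \dim I^\#(M_K(p/q))=q\,r_0(K)+|p-q\,\nu^\#(K)| . \]
\end{enumerate}
\end{prop}

By (1), a normalized knot satisfies
\begin{equation}\label{eq:Snu}
S(K)+2\nu(K)\le\dim\HF(M_K(n))+1
\end{equation}
for every integer $n\neq0$. The next inequality is likely to be familiar from the immersed curve description of knot Floer homology \cite{HRW}. We include an algebraic proof.

\begin{lem}\label{lem:hfk}
For every knot $K$ and every integer $n\neq0$,
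\[ \dim\HFK(K)\le2\dim\HF(M_K(n))+4 . \]
\end{lem}

\begin{proof}
Both sides are unchanged if we mirror $K$ and replace $n$ by $-n$. So assume that $K$ is normalized, and put $\nu=\nu(K)$.

Let $\mathcal K$ be the Koszul resolution of $\F$ over $\F[U,V]$. Since $C$ is free, $\widehat A$ is quasi-isomorphic to the mapping cone of $UV\colon C\to C$, and $C\otimes\mathcal K$ is quasi-isomorphic to $C/(U,V)$. The element $UV$ has Alexander degree zero and acts trivially on $C/(U,V)$. Hence the homology of $\widehat A\otimes\mathcal K$ in Alexander degree $s$ has dimension $2\dim\HFK(K,s)$.

Let $\Gamma_s$ be the mapping cone of $V\colon\widehat A_s\to\widehat A_{s+1}$. The part of $\widehat A\otimes\mathcal K$ in degree $s$ is the mapping cone of $U\colon\Gamma_s\to\Gamma_{s-1}$. Therefore
\[ 2\dim\HFK(K,s)\le\dim H_*(\Gamma_s)+\dim H_*(\Gamma_{s-1}). \]
We always have $\dim H_*(\Gamma_s)\le e_s+e_{s+1}+2$. For $s\ge\nu$, the relation $v_{s+1}\circ V=v_s\neq0$ shows that $V$ is non-zero on $H_*(\widehat A_s)$, and then $\dim H_*(\Gamma_s)\le e_s+e_{s+1}$. Using the symmetry $s\mapsto-s$, we obtain
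\[ 2\dim\HFK(K,s)\le e_{s-1}+2e_s+e_{s+1}+
\begin{cases}4&\text{if }|s|\le\nu,\\0&\text{if }|s|>\nu.\end{cases} \]
Summing over $s$ gives $\dim\HFK(K)\le2S(K)+4\nu+2$. Now apply \eqref{eq:Snu}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:floer}]
Take the knots $J_i$ of Theorem~\ref{thm:main} for $n=1$. We pass to a subsequence and, if necessary, mirror all the knots, so that they are all normalized. Then the manifolds $M_{J_i}(n)$ are all diffeomorphic for some $n=\pm1$.

By Lemma~\ref{lem:hfk}, the numbers $\dim\HFK(J_i)$ are bounded. By \eqref{eq:Snu} and Proposition~\ref{prop:formulas} (2), so are the integers
\[ S(J_i),\quad \nu(J_i),\quad r_0(J_i),\quad \nu^\#(J_i). \]
After passing to a further subsequence, all five quantities are constant. This proves (1), and (2) follows from Proposition~\ref{prop:formulas}.

The boundary of the maximal cusp of a hyperbolic knot has area at least $3.35$ \cite{CM}. On this torus the meridian has length at most $6$ \cite{Agol, Lackenby}. A slope $p/q$ with $q\ge12$ meets the meridian $q$ times, so its length is at least
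\[ 12\cdot3.35/6=6.7>2\pi . \]
Now (3) follows from Theorem~\ref{thm:FKP}.
\end{proof}

\appendix
\section{Other invariants}\label{sec:triangle}

For closed manifolds, very little about Floer homology is needed. Let $f$ be a non-negative real invariant of closed oriented $3$-manifolds. We say that $f$ satisfies the \emph{triangle inequality} if
\[ f(M_K(r))\le f(M_K(r'))+f(M_K(r'')) \]
whenever $K$ is a knot and $r,r',r''$ are slopes with pairwise intersection number one. The rank of any Floer theory with a surgery exact triangle relating these three manifolds is an example. This includes $\HF$ over any field.

\begin{prop}
There is a sequence of hyperbolic integral homology spheres, with volumes tending to infinity, on which every invariant satisfying the triangle inequality is bounded.
\end{prop}

\begin{proof}
Let $J_i$ be as in Theorem~\ref{thm:main} for $n=1$. The manifolds $M_{J_i}(1/12)$ are hyperbolic homology spheres with volumes tending to infinity, as in the proof of Theorem~\ref{thm:floer} (3). Let $Y$ be the common $1$-surgery. The slopes $\infty,1,0$ have pairwise intersection number one, and so do the slopes $0,1/q,1/(q+1)$ for $q\geq 1$. Hence $f(M_{J_i}(0))\le f(S^3)+f(Y)$, and induction on $q$ gives
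\[ f(M_{J_i}(1/q))\le q\,f(Y)+(q-1)f(S^3). \]
The right-hand side does not depend on $i$.
\end{proof}

\end{document}
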